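\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Ha}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\per}{\mathcal P}
\newcommand{\II}{\mathrm{II}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\defeq}{\coloneqq}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\title[The triple bubble theorem in hyperbolic spaces]{The triple bubble theorem in hyperbolic spaces of large dimension}
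\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multi-bubble conjecture has recently been proved in Euclidean space and on the sphere, by methods that depend on the curvature being nonnegative. Here we prove the triple bubble conjecture in hyperbolic space in all dimensions above a numerical constant: for any three volumes, the standard triple bubble is the only cluster of least perimeter. The main tools are a spectral gap for the second variation, and a bound on the area of the interfaces between the bubbles which does not depend on the volumes.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The cluster problem asks how to enclose and separate $k$ regions of given volumes with the least total area. Sullivan conjectured that in $\R^n$, for $k\le n+1$, the only solution is the \emph{standard $k$-bubble} \cite[Problem~2]{SM96}. The same conjecture has been made for the sphere $\mathbb S^n$ and for the hyperbolic space $\Hn$, see the survey \cite{Mil26}. The Euclidean double bubble was treated in \cite{FAB93} for $n=2$, by Hutchings, Morgan, Ritor\'e and Ros \cite{HMRR02} for $n=3$, and by Reichardt \cite{Rei08} for all $n$. The planar triple bubble is due to Wichiramala \cite{Wic04}. Milman and Neeman \cite{MN25a,MN23} then reached $k\le\min\{5,n\}$ in $\R^n$ and $\mathbb S^n$. In these two spaces the conjecture has now been proved by Wang \cite{Wan26a} for $k\le n$, and in the whole range by Lu, Wang, Xia and Zhang \cite{LWXZ26}, by Xu \cite{Xu26}, and in \cite{Sul26}.

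Such classification theorems underlie the study of partitions with several infinite regions. The lens of Alama, Bronsard and Vriend \cite{ABV25}, the peanut and the Reuleaux triangle are limits of double and triple bubbles \cite{NPT23}. They also underlie the quantitative theory. The stability inequalities of Bonacini, Cristoferi and Topaloglu \cite{BCT25} for the lens, and those of \cite{CLM17,Zha26} for the double bubble, concern configurations already known to be uniquely minimizing.

In hyperbolic space the classification itself is largely missing. After partial results in $\mathbb H^3$ \cite{CF02,CHH07}, Wang proved the double bubble conjecture in $\Hn$ for $n\ge3$ \cite{Wan26a} and the triple bubble conjecture in the hyperbolic plane \cite{Wan26b}. Both problems reduce to networks of curves. Milman and Xu \cite{MX25} showed that all standard bubbles in $\Hn$, $n\geq3$, have nonnegative second variation. The methods that work in $\R^n$ and $\mathbb S^n$ do not carry over. They take a trace over a family of conformal variations, and in $\Hn$ this trace is Lorentzian, so that one term has the wrong sign.

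In this paper we prove the triple bubble conjecture in $\Hn$, for all volumes and with uniqueness, whenever $n$ is larger than a numerical constant $n_0$ (Theorem~\ref{thm:main}). To our knowledge, this is the first solution of the problem for arbitrary volumes in a hyperbolic space where no reduction to curves is available. We do not compute $n_0$, and we make no claim about smaller dimensions or about four or more bubbles.

The heart of the proof is to show that the interfaces are umbilical. We may assume that the minimizer is symmetric about a totally geodesic plane. Let $y$ be the hyperbolic sine of the distance from this plane, and let $h$ be the norm of the traceless second fundamental form. The skew variations of Milman and Neeman \cite{MN25a} give $\int y^2h^2\le\mathcal Q$, where $\mathcal Q$ is the term with the wrong sign. We bound $\mathcal Q$ from above by testing stability with a second, rotationally invariant, variation. The orbits of the symmetry group produce a spectral gap of size $n-3$, and we arrive at
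\begin{equation}\label{eq:intro}
\int y^2h^2\le\mathcal Q\le\frac Cn\int y^4h^2 .
\end{equation}
For large volumes $y$ is large on the cluster, so \eqref{eq:intro} does not suffice. We therefore prove that the interfaces between the three bubbles have area bounded independently of the volumes. This confines all junctions to $\{y<100\}$, and Simons' identity then yields $\int y^4h^2\le C\int y^2h^2$. The argument leading to \eqref{eq:intro} fails only for clusters of revolution. We treat those by combining the face potential of Wang \cite{Wan26a}, the balancing argument of Hutchings \cite{Hut97}, and a weighted sum of variations of single components.

\medskip
Section~\ref{sec:main} fixes the notation and states the theorem. In Section~\ref{sec:selection} we select a convenient minimizer. Section~\ref{sec:far} studies it far from its plane of symmetry, Section~\ref{sec:gap} proves \eqref{eq:intro}, and Section~\ref{sec:rev} deals with clusters of revolution. The proof is completed in Section~\ref{sec:end}. Two appendices contain the properties of standard triple bubbles and a slicing lemma.

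\section{Definitions and main result}\label{sec:main}

\subsection{Minimizing clusters: definitions}
We write $m\defeq n-1$, and $\omega_j$ for the volume of the unit ball of $\R^j$. We realize $\Hn$ as the future sheet of $\{\ip pp=-1\}$ in the Minkowski space $\R^{n,1}$. For $a\in\R^{n,1}$ the function $p_a\defeq\ip pa$ satisfies $\nabla p_a=a+p_ap$ and $\nabla^2p_a=p_a\,\mathrm{Id}$ on $\Hn$.

Let $I_1(u)$ be the perimeter of the ball of volume $u$. If $R$ is its radius, then $I_1'(u)=m\coth R$ and $u\le\omega_n\sinh^nR$. Hence $I_1$ is concave and
\begin{equation}\label{eq:I1}
mu\le I_1(u)\le mu+n\omega_n^{1/n}u^{m/n}.
\end{equation}

\begin{definition}[Cluster]
A \emph{cluster} is a partition $\E=(\E(0),\dots,\E(3))$ of $\Hn$, up to null sets, into sets of finite perimeter, called \emph{chambers}, such that $v_i\defeq|\E(i)|<\infty$ for $i=1,2,3$. Its interfaces and its perimeter are
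\[
\E(i,j)\defeq\partial^*\E(i)\cap\partial^*\E(j),\qquad \per(\E)\defeq\sum_{i<j}\Ha^m(\E(i,j)).
\]
We denote by $I(v)$ the infimum of $\per$ over the clusters with volumes $v=(v_1,v_2,v_3)$, and we call $\E$ \emph{minimizing} if $\per(\E)=I(v)$.
\end{definition}

Two chambers are \emph{adjacent} if their interface has positive area. On $\E(i,j)$ the unit normal $\nu=\nu_{ij}$ points from $\E(i)$ to $\E(j)$, and $\II=\nabla\nu$. An integral without a domain is taken over $\bigcup_{i<j}\E(i,j)$ with respect to $\Ha^m$.

The next statement collects known results of Almgren \cite{Alm76}, Taylor \cite{Tay76}, Colombo, Edelen and Spolaor \cite{CES22}, and others. We refer to \cite[Chapter~13]{Mor16} for existence, to \cite[Theorem~1.1]{MN25b} for compactness and connectedness, and to \cite[Section~2]{MN25a} for the rest in the Riemannian setting. For \eqref{eq:Q} see also \cite[Section~3]{HMRR02} and \cite[Section~1.2]{MX25}.

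\begin{theorem}[Structure of minimizing clusters]\label{thm:structure}
For every $v\in(0,\infty)^3$ there is a minimizing cluster. Every minimizing cluster has open representatives such that $\Sigma\defeq\bigcup_i\partial\E(i)$ has the following properties.
\begin{enumerate}
\item $\Sigma$ is compact and connected, and $r^{-m}\Ha^m(\Sigma\cap B_r(x))$ is bounded in $x$ and $r$.
\item $\Sigma=\Sigma^1\cup\Sigma^2\cup\Sigma^3\cup\Sigma^4$. Here $\Sigma^1$ is the union of the interfaces, which are analytic. Along the $(n-2)$-manifold $\Sigma^2$ three distinct chambers meet at $120$ degrees, and their interfaces are smooth up to $\Sigma^2$. The set $\Sigma^4$ is closed and has dimension at most $n-4$, and $\Sigma^3$ is a relatively closed $(n-3)$-dimensional submanifold of $\Hn\setminus\Sigma^4$.
\item Every blow-up of $\E$ at a point $x$ is a conical partition of $\R^n$ that locally minimizes perimeter. A chamber absent from an open set in the blow-up is eventually absent from each compact subset of it along the blow-up sequence. If a blow-up consists of two half-spaces, then $x\in\Sigma^1$.
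\item There are \emph{pressures} $\kappa_0=0,\kappa_1,\kappa_2,\kappa_3$ such that $\tr\II=m\kappa$ on $\E(i,j)$, where $\kappa=\kappa_{ij}\defeq\kappa_i-\kappa_j$. For every smooth vector field $X$,
\begin{equation}\label{eq:first}
\int\dive_\Sigma X=m\int\kappa\ip X\nu=m\sum_{i=1}^3\kappa_i\int_{\E(i)}\dive X .
\end{equation}
\item Call a \emph{field} a family of functions $f_{ij}=-f_{ji}$ on the interfaces, smooth up to $\Sigma^2$, with $f_{ij}+f_{jl}+f_{li}=0$ on $\Sigma^2$. Set $f^*_{ij}\defeq(f_{il}+f_{jl})/\sqrt3$ on $\Sigma^2$, and let $\mu_{ij}=(\nu_{il}+\nu_{jl})/\sqrt3$ be the outer conormal. If a field $f$ vanishes near $\Sigma^3\cup\Sigma^4$ and $\delta V(f)\defeq\bigl(\sum_j\int_{\E(i,j)}f_{ij}\bigr)_{i=1}^3=0$, then
\begin{equation}\label{eq:Q}
Q(f)\defeq\int\Bigl(|\nabla^\Sigma f|^2-(|\II|^2-m)f^2\Bigr)-\sum_{i<j}\int_{\Sigma^2\cap\overline{\E(i,j)}}\II(\mu,\mu)ff^*\dd\Ha^{n-2}\ge0 .
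\end{equation}
\end{enumerate}
\end{theorem}

Let $L\defeq\Delta_\Sigma+|\II|^2-m$ be the Jacobi operator and $\nu_a\defeq\ip\nu a$. On each interface
\begin{equation}\label{eq:laplace}
\Delta_\Sigma p_a=m(p_a-\kappa\nu_a),\qquad L\nu_a=m(\kappa p_a-\nu_a).
\end{equation}

\subsection{Main result: minimality of the standard triple bubble}

\begin{definition}[Standard triple bubble]\label{def:standard}
Let $\kappa_1,\kappa_2,\kappa_3>1$, and let $c_1,c_2,c_3$ be future timelike vectors such that, with $\kappa_0=0$ and $c_0=0$,
\begin{equation}\label{eq:gram}
\ip{c_i-c_j}{c_i-c_j}+(\kappa_i-\kappa_j)^2=1\qquad\text{for }0\le i<j\le3 .
\end{equation}
Set $\ell_i(p)\defeq\kappa_i+\ip{c_i}p$. The \emph{standard triple bubble} with pressures $\kappa_i$ has the chambers $\{p\in\Hn:\ell_i(p)>\ell_j(p)\text{ for all }j\ne i\}$.
\end{definition}

This is the usual description of standard bubbles as Voronoi clusters, see \cite{MN25a,Mil26}. The six interfaces are umbilical and meet in threes at $120$ degrees. With two finite chambers instead of three, the same formulas define the standard double bubble. We will use that it is minimizing in $\Hn$ for all volumes and all $n\geq3$ \cite[Theorem~1.3]{Wan26a}. The following facts are proved in Appendix~\ref{app:standard}.

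\begin{proposition}\label{prop:standard}
Let $n\ge3$. For each $v\in(0,\infty)^3$ there is a standard triple bubble with volumes $v$, unique up to isometries. Its pressures $\kappa^*(v)$ and its perimeter $I_*(v)$ have these properties.
\begin{enumerate}
\item $I_*$ is symmetric and concave, and $\nabla I_*=m\kappa^*$.
\item If $\coth R_i=\kappa_i^*$, then $v_i\le|B_{R_i}|$. Equivalently, $m\kappa^*_i\le I_1'(v_i)$.
\item If $v_i\ge v_j$, then $1\le\kappa_j^*/\kappa_i^*\le(v_i/v_j)^{1/n}$.
\item $I_*$ has a symmetric, concave, nondecreasing and upper semicontinuous extension to $[0,\infty)^3$, with $I_*\le I$ on the boundary. For each $\e>0$ the function $I_*(v)-m(1+\e)\sum_iv_i$ is bounded above.
\end{enumerate}
\end{proposition}

We can now state our result. Its proof is concluded in Section~\ref{sec:end}.

\begin{theorem}[Triple bubble theorem]\label{thm:main}
There is an integer $n_0$ with the following property. Let $n\ge n_0$, let $v\in(0,\infty)^3$, and let $\E$ be a cluster in $\Hn$ with volumes $v$. Then
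\[
\per(\E)\ge I_*(v),
\]
with equality if and only if $\E$ is a standard triple bubble, up to null sets.
\end{theorem}

\section{Selection of the volumes and symmetry}\label{sec:selection}

In this section we reduce the theorem to a special class of minimizers. As in \cite{MN22}, we work at a point where a perturbation of $I_*$ touches $I$ from below. The symmetry is obtained by the reflection argument of \cite{Hut97}. We assume $n\geq6$ from now on.

\begin{definition}[Extremal cluster]
A minimizing cluster $\E$ with volumes $v_1\ge v_2\ge v_3>0$ is \emph{extremal} if the following two conditions hold.
\begin{enumerate}
\item Its chambers are invariant under $SO(V^\perp)$, for a subspace $V\subset\R^{n,1}$ isometric to $\R^{2,1}$.
\item For some $\e\in[0,1)$, the function $\psi(u)\defeq I_*(u)-m\e\sum_iu_i$ satisfies
\begin{equation}\label{eq:extremal}
\per(\E')-\per(\E)\ge\psi(v')-\psi(v)\qquad\text{for every cluster $\E'$, with any volumes $v'$.}
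\end{equation}
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:reduction}
If every extremal cluster in $\Hn$ is standard, then the conclusion of Theorem~\ref{thm:main} holds in $\Hn$.
\end{proposition}

\begin{proof}
\step{Step 1: symmetrization.}
Let $\E$ be minimizing. By the Borsuk--Ulam theorem, every subspace of $\R^{n,1}$ of dimension at least $4$ contains a vector $N\neq0$ such that $\{p_N>0\}$ contains half the volume of each finite chamber. Such an $N$ is spacelike. Doubling either half of $\E$ by reflection in $N^\perp$ gives a cluster with volumes $v$. The average of the two perimeters is $\per(\E)-\Ha^m(\Sigma\cap N^\perp)$. So both doubles are minimizing, and $\Ha^m(\Sigma\cap N^\perp)=0$.

We repeat this on each double, choosing each new $N$ orthogonal to the earlier ones. After $n-2$ steps we have finitely many minimizers, each invariant under the reflections in an orthonormal basis of some $V^\perp$, with $V\cong\R^{2,1}$. Each is then invariant under $-\mathrm{Id}_{V^\perp}$, so every $N\in V^\perp\setminus\{0\}$ bisects its finite chambers.

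Suppose that at a point $x\in\Sigma^1\setminus V$ of such a minimizer the normal is not orthogonal to the $SO(V^\perp)$-orbit. Then there is a unit vector $N\in V^\perp\cap x^\perp$ with $0<|\nu_N(x)|<1$. Doubling across $N^\perp$ gives a minimizer whose blow-up at $x$ is a wedge with angle different from $\pi$, against Theorem~\ref{thm:structure}(iii). Hence the generators of $SO(V^\perp)$ are tangent to all interfaces, and the chambers are invariant.

If both doubles of a minimizer are standard, so is the minimizer. Indeed, they have the same pressures, their vectors $c_i$ are orthogonal to $N$, and their traces on $N^\perp$ agree. The trace contains an open piece of the sphere $\{\ell_i=0\}\cap N^\perp$, which determines $c_i$. Going backwards, $\E$ is standard if all the invariant minimizers with volumes $v$ are.

\step{Step 2: choice of the volumes.}
The function $I$ is lower semicontinuous on $[0,\infty)^3$. To see this, note that in the upper half-space model the map $(x',x_n)\mapsto(x',\lambda x_n)$, $\lambda\ge1$, is $1$-Lipschitz and multiplies volumes by $\lambda^{-m}$. Let $v^j\to v$, and take bounded almost minimizers with volumes $v^j$. Add to the exterior the chambers with $v_i=0$, apply this map with $\lambda_j\to1$, and add small balls far away to reach the volumes $v$. This gives $I(v)\le I(v^j)+o(1)$.

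Suppose that $I<I_*$ somewhere. Then for small $\e>0$ the function $\psi-I$ is positive somewhere. By Proposition~\ref{prop:standard}(iv) and \eqref{eq:I1}, it is upper semicontinuous, nonpositive on the boundary, and tends to $-\infty$ at infinity. So it has a positive maximum at an interior point $v$, and we may order the volumes. By Step~1 there is an extremal cluster with these volumes. It is standard, so $I(v)=I_*(v)$, a contradiction.

Thus $I\ge I_*$, with equality in the interior. Now every minimizer satisfies \eqref{eq:extremal} with $\e=0$, and Step~1 shows that it is standard.
\end{proof}

In the rest of the paper $\E$ is an extremal cluster and $\kappa^*=\kappa^*(v)$. The letters $c,C$ denote positive numerical constants, independent of $n$ and $\E$. \emph{Statements about $\E$ are made for $n$ larger than a numerical constant.}

\begin{lemma}\label{lem:extremal}
The following hold.
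\begin{enumerate}
\item $\kappa_i=\kappa_i^*-\e$ for $i=1,2,3$. In particular $0<\kappa_1\le\kappa_2\le\kappa_3$.
\item If $\E'$ is obtained by moving a set of volume $u$ from one chamber to another, then $\per(\E)\le\per(\E')+I_1(u)$.
\item $\E(0)$ is connected.
\item If $v_i>2v_j$, every component of $\E(i)$ adjacent to $\E(j)$ has volume greater than $v_i/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:extremal} along flows and using \eqref{eq:first} gives (i). Since $0<\partial_i\psi(u)\le I_1'(u_i)$ and $I_1$ is concave, \eqref{eq:extremal} gives (ii). Adding a bounded component of $\E(0)$ to an adjacent chamber would lower $\per$ and raise $\psi$, which proves (iii). Finally, suppose that a component as in (iv) has volume at most $v_i-v_j$, and move it to $\E(j)$. This lowers $\per$. The new volume vector lies on the segment joining $v$ to the vector with $v_i$ and $v_j$ exchanged. As $\psi$ is symmetric and concave, it does not decrease, against \eqref{eq:extremal}.
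\end{proof}

\section{Estimates far from the plane of symmetry}\label{sec:far}

The goal of this section is Proposition~\ref{prop:decay}. We write the $V^\perp$-component of $p\in\Hn$ as $y\,\omega$, with $|\omega|=1$ and $y=\sinh\rho$. Thus $\rho$ is the distance from the plane $\Hn\cap V$. The orbits are spheres of dimension
\[
d\defeq n-3
\]
and measure $W\defeq(n-2)\omega_{n-2}\,y^d\ge\omega_ny^d$. The quotient is a half-space of $\mathbb H^3$. We denote its balls by $D_r(x)$, and we use the same name for an invariant set and for its quotient.

Since $\nu$ is orthogonal to the orbits, on $\Sigma^1\cap\{y>0\}$ we can write
\begin{equation}\label{eq:w}
\nu=w+\tau p,\qquad w\in V,\qquad\tau=\ip wp=\frac{\partial_\nu y}y,\qquad|\tau|\le\coth\rho .
\end{equation}
The principal curvatures along the orbits are equal to $\tau$. We set
\[
h\defeq|\II-\kappa\,\mathrm{Id}|,\qquad\sigma\defeq y(\kappa-\tau).
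\]
The two remaining eigenvalues of $\II-\kappa\,\mathrm{Id}$ add up to $d(\kappa-\tau)$, and therefore
\begin{equation}\label{eq:sigma}
d^2\sigma^2\le2y^2h^2 .
\end{equation}

\subsection{Density and area bounds}

\begin{lemma}\label{lem:density}
Let $x\in\overline{\E(i)}$ with $y=y(x)>0$. Then $\Ha^3(\E(i)\cap D_r(x))\ge cr^3$ for $r\le\min\{y,1\}/n^2$. If $i\ge1$, then also $\kappa_i^*\tanh\rho(x)\le4$.
\end{lemma}

\begin{proof}
On these balls $W$ is comparable to $W(x)$. Let $g(r)\defeq\Ha^3(\E(i)\cap D_r(x))>0$. We move $\E(i)\cap D_r(x)$ to the chamber with which it shares the largest interface. By Lemma~\ref{lem:extremal}(ii), for almost every $r$,
\[
\Ha^2(\partial\E(i)\cap D_r(x))\le Cg'(r)+C\,\frac{I_1(CW(x)g(r))}{W(x)}.
\]
By \eqref{eq:I1} and $g\le Cr^3$, the last term is at most
\[
Cn\,g^{2/3}\Bigl(g^{1/3}+(g^{1/3}/y)^{1-3/n}\Bigr)\le\frac Cn\,g^{2/3}.
\]
The three-dimensional isoperimetric inequality gives $g'\ge cg^{2/3}$, whence the first claim.

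For $i\geq1$ it follows that $c\,n^{-6}\omega_n\min\{y,1\}^n\le v_i\le\omega_n\sinh^nR_i$, where $\coth R_i=\kappa_i^*$. So $\min\{y,1\}\le2\sinh R_i$. If $\sinh R_i\le1/3$ this gives $\kappa_i^*y\le2\cosh R_i\le4$. Otherwise $\kappa_i^*\le\sqrt{10}$.
\end{proof}

For a future null vector $\xi$, set $s_\xi\defeq-p_\xi$ and $e_\xi\defeq\nabla\log s_\xi$. This is the unit normal to the horospheres centered at $\xi$. We call $\xi$ \emph{generic} if $\nu\ne\pm e_\xi$ almost everywhere on $\Sigma^1$. By analyticity, only countably many rays are not generic.

\begin{lemma}\label{lem:area}
Let $\Lambda\defeq12\,\omega_m8^m$. The total area $A_{\rm in}$ of the interfaces between finite chambers is at most $\Lambda$. For every $i\ge1$ and every generic $\xi$ there is a Borel function $b:(0,\infty)\to[-1,1]$ with
\begin{equation}\label{eq:tilt}
\int_{\partial\E(i)}\bigl(\ip\nu{e_\xi}-b(s_\xi)\bigr)^2\dd\Ha^m\le2\Lambda .
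\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:slicing} to the three finite chambers, with the same $\xi$ and with $\alpha=\arcsin\frac14$, so that $\cot\frac\alpha2<8$. On $\E(i,0)$ the integrand is at most $1$. On $\E(i,j)$, $i,j\geq1$, the two integrands add up to
\[
(\cos\beta_i-\cos\beta_j)\ip\nu{e_\xi}+(\sin\beta_i+\sin\beta_j)|\nu^\perp|\le2\sin\frac{\beta_i+\beta_j}2\le\frac12 .
\]
Hence $\sum_iI_1(v_i)-\Lambda/2\le\per(\E)-A_{\rm in}/2$. Comparison with three disjoint balls gives $\per(\E)\le\sum_iI_1(v_i)$, so $A_{\rm in}\le\Lambda$.

The perimeters of the finite chambers add up to $\per(\E)+A_{\rm in}$. By the isoperimetric inequality, that of $\E(i)$ is then at most $I_1(v_i)+\Lambda$. Now \eqref{eq:tilt} follows from Lemma~\ref{lem:slicing} with $\alpha=\pi$ and $b=\cos\beta$, because $1-\cos(\gamma-\beta)\ge\frac12(\cos\gamma-\cos\beta)^2$.
\end{proof}

\subsection{Regularity and decay}

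\begin{proposition}\label{prop:far}
No point with $y\ge100$ lies in the closures of two finite chambers. In particular $\Sigma\cap\{y\ge100\}\subset\Sigma^1$. Moreover, $h\le y^{-3}$ on $\Sigma\cap\{y\ge200\}$.
\end{proposition}

\begin{proof}
Let $x\in\partial\E(i)$, $i\ge1$, with $y=y(x)\ge100$. Set $r\defeq n^{-2}$ and $\Gamma\defeq\partial\E(i)\cap D_r(x)$. By Lemma~\ref{lem:density} and the relative isoperimetric inequality, $\Ha^2(\Gamma)\ge cr^2$. Also,
\begin{equation}\label{eq:small}
n^{6}y^4\,\frac{\Lambda}{W(x)}\le Cn^68^ny^{7-n}\le y^{-n/2}.
\end{equation}

\step{Step 1: $w$ is almost constant on $\Gamma$.}
Let $o$ be the point of $\Hn\cap V$ closest to $x$. We give $V$ the Euclidean norm determined by $o$. Take $\theta\in\Hn\cap V$ within distance $1$ of $o$, and a unit vector $N\in V^\perp$, such that $\xi=\theta+N$ is generic. With $s=s_\xi=-p_\theta-y\ip\omega N$ and $w_\theta\defeq\ip w\theta$, formula \eqref{eq:w} gives $\ip\nu{e_\xi}=\tau-w_\theta/s$.

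Let $s_0\defeq-p_\theta(x)\in[y,Cy]$ and $J\defeq[s_0,s_0+y/\sqrt n]$. On the orbit of any point of $D_r(x)$, the variable $s$ has probability density at least $c/|J|$ on $J$. This is because $\ip\omega N$ has density at least $c\sqrt n$ on $[-2/\sqrt n,2/\sqrt n]$. Hence \eqref{eq:tilt} implies
\[
\int_\Gamma\frac1{|J|}\int_J\bigl(\tau s-w_\theta-s\,b(s)\bigr)^2\dd s\dd\Ha^2\le\frac{Cy^2\Lambda}{W(x)} .
\]
The left side does not increase if we replace $s\,b(s)$ by its projection in $L^2(J)$ onto the affine functions. Every affine function $g$ satisfies $g(0)^2\le Cn|J|^{-1}\int_Jg^2$. So $w_\theta$ differs from a constant by at most $Cny^2\Lambda/W(x)$ in squared $L^2(\Gamma)$-norm. Using three uniformly independent vectors $\theta$, and then \eqref{eq:small}, we find $\bar w\in V$ such that $X\defeq\bar w+p_{\bar w}\,p=\nabla p_{\bar w}$ satisfies
\begin{equation}\label{eq:excess}
\int_\Gamma|\nu-X|^2\dd\Ha^2\le Cy^2\int_\Gamma|w-\bar w|^2\dd\Ha^2\le r^2y^{-n/2}.
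\end{equation}
Note that $|\tau-p_{\bar w}|=|\ip{\nu-X}{\nabla y}|/y\le2|\nu-X|$. Hence $|X|+|p_{\bar w}|\le C$ at some point of $\Gamma$. Since $\nabla X=p_{\bar w}\,\mathrm{Id}$, the field $X$ and its derivatives are bounded on $D_r(x)$.

\step{Step 2: blow-up.}
Consider any sequence of dimensions $n\to\infty$, of extremal clusters, and of points $x$ as above. Rescale $D_r(x)$ to the unit ball of $\R^3$ in normal coordinates. Along a subsequence, $X$ converges in $C^1$ to a constant unit vector. By \eqref{eq:excess} and the divergence theorem, the area of $\Gamma$ stays bounded. For the same reason $\E(i)$ converges, along a further subsequence, to a set whose normal is this constant vector, and the perimeter measures converge as well. By Lemma~\ref{lem:density}, the limit is a half-space whose boundary contains the origin.

Suppose that $x$ also lies in the closure of a finite chamber $\E(j)$, $j\neq i$. Then $\E(j)$ converges to the complementary half-space. By Lemma~\ref{lem:density} the other two chambers are eventually absent from $D_{r/2}(x)$. Therefore $A_{\rm in}\ge cr^2W(x)$, against Lemma~\ref{lem:area} and \eqref{eq:small}. This proves the first claim for large $n$. Near a point with $y\geq100$ the quotient of $\Sigma$ is thus the boundary of a single almost minimizing set in dimension three, and so it is smooth.

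\step{Step 3: curvature.}
Let $y\ge200$. Then $\Gamma$ is a smooth surface with mean curvature $m\kappa_i-d\tau$, and $0<\kappa_i\le5$ by Lemma~\ref{lem:density}. After rescaling, this mean curvature is $O(1/n)$. By Step~2 and Allard's theorem \cite{All72}, for large $n$ the rescaled surface is a $C^{1,1/2}$ graph in a ball of fixed radius, with uniform bounds. The coefficients of its equation are uniformly smooth, so Schauder estimates give uniform $C^3$ bounds in a smaller ball.

We apply the two-dimensional interpolation inequality $\|g\|_{C^1}\le C\|g\|_{L^2}^{1/3}\|g\|_{C^2}^{2/3}$ to $g=\nu-X$. By \eqref{eq:excess}, after scaling back, all principal curvatures of $\Sigma$ at $x$ differ from $p_{\bar w}(x)$ by at most $Cn^2y^{-n/12}$. Hence $h(x)\le Cn^3y^{-n/12}\le y^{-3}$.
\end{proof}

\begin{proposition}\label{prop:decay}
We have $\int y^4h^2\le C\int y^2h^2$.
\end{proposition}

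\begin{proof}
We work on $\partial\E(i)\cap\{y\ge200\}$, $i\geq1$, and all derivatives are tangential. There $\kappa=\kappa_i\in(0,5]$ and $|\kappa-\tau|\le h\le y^{-3}$. From \eqref{eq:laplace} and \eqref{eq:w},
\[
|\nabla y|^2=1+y^2(1-\tau^2),\qquad y\Delta y=d+my^2(1-\kappa\tau).
\]
At a maximum point of $y$ we have $\tau^2=1+y^{-2}$, so $\kappa>1$. With $B\defeq y^2(\kappa^2-1)>0$ it follows that
\[
|\nabla y|^2\le2,\qquad y\Delta y\ge d-m(B+0.03).
\]
Simons' identity \cite{NS69} for $\II_0\defeq\II-\kappa\,\mathrm{Id}$ gives
\[
\tfrac12\Delta h^2=|\nabla\II_0|^2+m(\kappa^2-1)h^2-h^4+m\kappa\tr\II_0^3\ge|\nabla h|^2+m(B-0.03)\frac{h^2}{y^2}.
\]
Let $\chi=\chi(y)$ vanish for $y\le200$. Multiplying by $\chi^2$ and integrating, we get
\[
\int|\nabla(\chi h)|^2+m\int(B-0.03)\frac{\chi^2h^2}{y^2}\le\int|\nabla\chi|^2h^2\le2\int\chi'(y)^2h^2 .
\]
On the other hand, expanding $\int|\nabla(\chi h)+\chi h\nabla\log y|^2\ge0$ gives
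\[
\int|\nabla(\chi h)|^2\ge\int\bigl(y\Delta y-2|\nabla y|^2\bigr)\frac{\chi^2h^2}{y^2}\ge\int\bigl(d-m(B+0.03)-4\bigr)\frac{\chi^2h^2}{y^2}.
\]
The terms containing $B$ cancel, and we are left with $\frac n2\int\chi^2y^{-2}h^2\le2\int\chi'(y)^2h^2$. Choose $\chi=y^3$ for $y\ge400$. Then
\[
\Bigl(\frac n2-18\Bigr)\int_{\{y\ge400\}}y^4h^2\le C\int_{\{200\le y\le400\}}h^2 .
\]
On $\{y\le400\}$ we have $y^4h^2\le400^2y^2h^2$, and the claim follows.
\end{proof}

\section{Second variation and a spectral gap}\label{sec:gap}

In this section we prove the following dichotomy.

\begin{proposition}\label{prop:dichotomy}
Either $h\equiv0$, or $\E$ is invariant under the rotations about a geodesic contained in $\Hn\cap V$.
\end{proposition}

We need cutoff functions. The orbits in $\{y>0\}$ have dimension $n-3$. So $\Sigma^4\subset\{y=0\}$, and $\Sigma^3\cap\{y\ge\delta\}$ is a finite union of orbits for each $\delta>0$. By Theorem~\ref{thm:structure}(i), the area of $\Sigma\cap\{y\le\delta\}$ is $O(\delta^{n-3})$. We cut off linearly near $\{y=0\}$, and logarithmically near the remaining orbits of $\Sigma^3$. This gives smooth invariant functions $0\le\eta_k\le1$ that vanish near $\{y=0\}\cup\Sigma^3$, are eventually equal to $1$ on each compact subset of the complement, and satisfy $\int|\nabla\eta_k|^2\to0$.

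We call a field $f$ on $\Sigma\cap\{y>0\}$ \emph{compatible} if, at each point of $\Sigma^2$, the quantity $\partial_\mu f-\II(\mu,\mu)f^*$ has the same value on the three sheets $(i,j)$, $(j,l)$, $(l,i)$. This is the conformal boundary condition of \cite{MN25a}.

\begin{lemma}\label{lem:gap}
Let $f$ be a bounded compatible field with $\delta V(f)=0$ and $Lf=d\,y^{-2}f+g$, where $g$ is bounded. Then $d\int y^{-2}f^2\le-\int fg$.
\end{lemma}

\begin{proof}
We integrate by parts in $Q(\eta_kf)$. The terms on $\Sigma^2$ cancel by compatibility, because the three values of $f$ add up to zero. So $Q(\eta_kf)=\int|\nabla^\Sigma\eta_k|^2f^2-\int\eta_k^2fLf$. Since $\delta V(\eta_kf)\to0$, we can restore the volume constraint by adding small multiples of fixed fields supported in $\Sigma^1\cap\{y>0\}$. This changes $Q$ by $o(1)$, and we conclude by \eqref{eq:Q}.
\end{proof}

Below, $N$ runs over an orthonormal basis of $V^\perp$ and $\omega_N\defeq\ip\omega N$. Thus $p_N=y\omega_N$ and $\nu_N=\tau y\omega_N$. For $\theta\in V$ we let $K_N\defeq p_N\nabla p_\theta-p_\theta\nabla p_N$. This is a Killing field, with normal component $yw_\theta\,\omega_N$.

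\begin{lemma}\label{lem:fields}
Let $\theta\in V$. The fields $y\tau$ and $yw_\theta$ are bounded and compatible, and
\[
L(y\tau)=\frac{d}{y^2}\,y\tau+m\sigma,\qquad L(yw_\theta)=\frac d{y^2}\,yw_\theta,\qquad\int\sigma yw_\theta=0 .
\]
\end{lemma}

\begin{proof}
Boundedness follows from \eqref{eq:w}. For an invariant function $f$ we have $L(f\omega_N)=(Lf-d\,y^{-2}f)\,\omega_N$. The two equations then follow from \eqref{eq:laplace} and from $L\ip{K_N}\nu=0$.

Let $X$ be a conformal vector field and $f=\ip X\nu$. On $\Sigma^2$ we have $f^*=\ip X\mu$, so
\[
\partial_\mu f-\II(\mu,\mu)f^*=\ip{\nabla_\mu X}\nu+\ip{\nabla_{X'}\nu}\mu ,
\]
where $X'$ is the part of $X$ tangent to $\Sigma^2$. The three frames $(\mu,\nu)$ differ by constant rotations, and $\nabla X$ is a multiple of the identity plus a skew map. So both terms are the same on the three sheets. We apply this to $\nabla p_N$ and to $K_N$. Since $\Sigma^2$ is a union of orbits, $\partial_\mu\omega_N=0$, and compatibility follows.

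Finally, let $Y\defeq\sum_Np_NK_N$. Since $\ip{\nabla p_N}{K_N}=-p_\theta$, we have
\[
\ip Y\nu=y^2w_\theta,\qquad\dive Y=-(n-2)p_\theta,\qquad\dive_\Sigma Y=-(n-2)p_\theta-\tau y^2w_\theta .
\]
Set $Z\defeq\sum_i\kappa_i\int_{\E(i)}p_\theta$. Formula \eqref{eq:first} for $\nabla p_\theta$ gives $\int p_\theta=nZ$. For $Y$ it gives
\[
\int\kappa y^2w_\theta=-(n-2)Z,\qquad\int\tau y^2w_\theta=-(n-2)nZ+m(n-2)Z=-(n-2)Z .
\]
The difference of these two integrals is $\int\sigma yw_\theta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
Set $\mathcal Q\defeq-m\int\sigma y\tau$, which is finite.

\step{Step 1: lower bound for $\mathcal Q$.}
Following \cite{MN25a}, we test \eqref{eq:Q} with the four fields $f^l_{ij}\defeq(\delta_{il}-\delta_{jl})\,\eta_kp_N$, $l=0,\dots,3$. They have mean zero on every orbit, so $\delta V(f^l)=0$. On each sheet $\sum_l(f^l)^2=2\eta_k^2p_N^2$, and $\sum_lf^l(f^l)^*=0$ on $\Sigma^2$. We sum over $l$, let $k\to\infty$, and apply \eqref{eq:first} to $p_N\nabla p_N$:
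\[
\int|\II|^2p_N^2\le\int\bigl(|\nabla^\Sigma p_N|^2+mp_N^2\bigr)=m\int\kappa p_N\nu_N .
\]
Now sum over $N$ and use $|\II|^2=h^2+m\kappa^2$ and $\kappa y=\sigma+\tau y$. We get
\begin{equation}\label{eq:lower}
\int y^2h^2\le-m\int\kappa y\sigma=\mathcal Q-m\int\sigma^2\le\mathcal Q .
\end{equation}

\step{Step 2: the degenerate case.}
Suppose that $\delta V(yw_\theta)=0$ for some $\theta\in V\setminus\{0\}$. Lemmas~\ref{lem:gap} and~\ref{lem:fields} give $w_\theta\equiv0$. So the fields $K_N$ are tangent to the interfaces, and their flows preserve the chambers. As $\E(1)$ is bounded, $\theta$ is spacelike. Hence $\E$ is invariant under the rotations about the geodesic $\Hn\cap V\cap\theta^\perp$.

\step{Step 3: upper bound for $\mathcal Q$.}
Otherwise $\theta\mapsto\delta V(yw_\theta)$ is an isomorphism of $V$ onto $\R^3$. So there is $\theta$ such that $f\defeq y(\tau+w_\theta)$ has $\delta V(f)=0$. By Lemmas~\ref{lem:gap} and~\ref{lem:fields},
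\[
d\int\frac{f^2}{y^2}\le-m\int\sigma f=\mathcal Q,\qquad\text{while}\qquad\mathcal Q^2\le m^2\int y^2\sigma^2\int\frac{f^2}{y^2}.
\]
Hence $\mathcal Q\le\frac{m^2}d\int y^2\sigma^2$. Combining this with \eqref{eq:lower}, \eqref{eq:sigma} and Proposition~\ref{prop:decay}, we obtain
\[
\int y^2h^2\le\mathcal Q\le\frac{2m^2}{d^3}\int y^4h^2\le\frac Cn\int y^2h^2 .
\]
The left side is finite, so $h\equiv0$ when $n>C$.
\end{proof}

\section{Clusters of revolution}\label{sec:rev}

In this section we treat the second alternative of Proposition~\ref{prop:dichotomy}.

\begin{proposition}\label{prop:rev}
If $\E$ is invariant under the rotations about a geodesic in $\Hn\cap V$, then $h\equiv0$.
\end{proposition}

We work in a closed half-plane bounded by this geodesic, the \emph{axis}, and orthogonal to $\Hn\cap V$. Its metric is $\mathrm d\rho^2+\cosh^2\!\rho\dd t^2$, and $\rho$, $y$, $\tau$ keep their meaning on it. The words \emph{up} and \emph{down} refer to $\rho$.

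The only minimal cone of revolution is the hyperplane orthogonal to the axis. So by Theorem~\ref{thm:structure}(iii) the points of $\Sigma$ on the axis are regular. Hence $\Sigma$ cuts the half-plane in a finite connected network, whose edges end at triple junctions or on the axis. The components of its complement are the \emph{faces}. A face has \emph{label} $i$ if it lies in $\E(i)$.

On an oriented edge let $\varphi$ be the angle from $\partial_\rho$ to $\nu$, and use arclength $s$ with $\rho'=-\sin\varphi$ and $t'\cosh\rho=\cos\varphi$. Then $\tau=\coth\rho\cos\varphi$, and the curvature $k$ of the edge satisfies
\begin{equation}\label{eq:ode}
k=\varphi'+\tanh\rho\cos\varphi=\tau+m(\kappa-\tau)=\kappa+(n-2)(\kappa-\tau).
\end{equation}
It follows that the flux $F_e\defeq y^m(\kappa-\tau)$ is constant on each edge $e$, compare \cite{KKMS92}. It vanishes on the edges that reach the axis, and the three fluxes at a junction add up to zero. So, as in \cite{Wan26a}, there is a function $F$ on the faces such that
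\[
F_e=F(A)-F(B)\qquad\text{if $\nu$ points from $A$ to $B$,}
\]
and $F=0$ on the faces that meet the axis. We call a face \emph{positive} or \emph{negative} according to the sign of $F$. Such a face is bounded and its closure misses the axis. By \eqref{eq:ode} it is enough to prove that $F\equiv0$.

For an oriented edge $e$ with endpoints $x_1,x_2$ we set
\[
K_e\defeq\int_eky\dd s,\qquad a_e\defeq\int_e\tau y\dd s=\int_e\cosh^2\!\rho\dd t,\qquad Y_e\defeq\frac{y(x_1)+y(x_2)}{\sqrt3}.
\]
By \eqref{eq:ode},
\begin{equation}\label{eq:signs}
F_e\ge0\quad\Longrightarrow\quad K_e\ge a_e\quad\text{and}\quad K_e\ge\kappa\int_ey\dd s .
\end{equation}

\begin{lemma}\label{lem:face}
For every face $A$, with its edges oriented outwards, $\sum_{e\subset\partial A}F_e(K_e+Y_e)\le0$.
\end{lemma}

\begin{proof}
Let $N$ run over an orthonormal basis of the orthogonal complement of the axis in $\R^{n,1}$. We test \eqref{eq:Q} with the field equal to $p_N$ on the hypersurface generated by $\partial A$, and to $0$ elsewhere. Then we sum over $N$, integrate by parts, and divide by the area of $\mathbb S^{n-2}$.

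By \eqref{eq:laplace} and \eqref{eq:ode}, $\sum_Np_NLp_N=(|\II|^2-m\kappa\tau)y^2=mk(\kappa-\tau)y^2$. So an edge $e$ contributes $-mF_eK_e$. At a junction, the two edges $e,e'$ of $A$ have $f^*=f/\sqrt3$ and $\mu+\mu'=(\nu+\nu')/\sqrt3$. So the junction contributes
\[
y^{n-2}\Bigl(y\,\partial_{\mu+\mu'}y-y^2\,\frac{k+k'}{\sqrt3}\Bigr)=-\frac{y^n}{\sqrt3}\bigl(k-\tau+k'-\tau'\bigr)=-\frac{my}{\sqrt3}(F_e+F_{e'}).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:lowest}
Suppose that there is a negative face. Then only one face of label $1$ is adjacent to faces of label $2$ or $3$. It is negative, and it is adjacent to a face of label $3$ that is not negative.
\end{lemma}

\begin{proof}
As in \cite{Wan26a}, consider a lowest point $x$ of the closure of the union of the negative faces. Suppose that $x$ is interior to an edge, oriented out of the negative face. Then $\varphi=\pi$ and $\varphi'\ge0$ at $x$, so $k\ge-\tanh\rho>\tau$. This contradicts $F_e<0$.

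So $x$ is a junction, and exactly one of its three faces is negative. Let $i$ be the label of that face. Its two outer normals at $x$ make angles of at most $60$ degrees with $-\partial_\rho$. Since the fluxes are negative, both other labels $j$ at $x$ satisfy
\[
\kappa_i-\kappa_j<\tau\le-\tfrac12\coth\rho(x).
\]
By Lemma~\ref{lem:extremal}(iii), $i\ne0$. Hence $i=1$, and the other labels are $2$ and $3$. Lemma~\ref{lem:density} now gives $\kappa_2^*-\kappa_1^*\ge\kappa_2^*/8$. By Proposition~\ref{prop:standard}(iii), $v_1\ge(8/7)^nv_2>2v_2\ge2v_3$. We conclude by Lemma~\ref{lem:extremal}(iv).
\end{proof}

\begin{lemma}\label{lem:edge}
If an edge $e$ is oriented from a negative face $B$ to a positive face $A$, then $K_e\le Y_e$.
\end{lemma}

\begin{proof}
We have $F_e<0$, so $k<\kappa<\tau$ on $e$. If $\kappa\le0$ there is nothing to prove. If $\kappa>0$, the label of $A$ is smaller than that of $B$. It is not $0$ by Lemma~\ref{lem:extremal}(iii), and it is not $1$ by Lemma~\ref{lem:lowest}. So $A$ has label $2$ and $B$ has label $3$. Since $\tau>0$, the edge $e$ is a graph over the axis, with $B$ below it.

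\step{Case 1: $v_2\le2v_3$.}
By Proposition~\ref{prop:standard}(iii) we have $\kappa\le\kappa_3^*/n$. So $\kappa\tanh\rho\le4/n$ on $e$, by Lemma~\ref{lem:density}. At a critical point of $\rho$ on $e$ we have $\tau=\coth\rho$, hence $k<0$, and the point is a strict local minimum. So there is at most one such point. Where $k>0$ we have $\tau<2\kappa$, hence $\cos\varphi\le8/n$ and $\mathrm ds\le2|\mathrm d\rho|$. Therefore
\[
K_e\le2\kappa\sum_{j=1}^2\bigl(\cosh\rho(x_j)-1\bigr)\le2\kappa\sum_{j=1}^2y(x_j)\tanh\rho(x_j)\le\frac8n\sum_{j=1}^2y(x_j)\le Y_e .
\]

\step{Case 2: $v_2>2v_3$.}
By Lemmas~\ref{lem:extremal} and~\ref{lem:lowest}, at most three faces are adjacent to $B$. Since the network is connected, $\partial B$ is a Jordan curve. By planarity, two neighbors cannot occur along it in the pattern $A_1\dots A_2\dots A_1\dots A_2$. Consecutive edges have different neighbors, so $B$ has at most four edges.

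Orient these edges out of $B$. Each of them has $\kappa\ge0$, so \eqref{eq:ode} gives
\begin{equation}\label{eq:turn}
\varphi'\ge(n-2)\coth\rho\,|\cos\varphi|\qquad\text{where }\cos\varphi\le0 .
\end{equation}
We claim that on each edge the set $\{\cos\varphi<0\}$ has at most two components. If $\kappa=0$, the sign of $\cos\varphi$ is constant because the flux is. If $\kappa>0$, then $\varphi$ crosses the values $\frac\pi2+\pi\mathbb Z$ only upwards. With three components, $\varphi$ would go from $0$ to $2\pi$ along an interior arc. Let $o$ be the point of the axis below the start of this arc. The radial direction from $o$ has angle $\varphi_o\in(-\frac\pi2,\frac\pi2)$, so $\varphi-\varphi_o$ goes from $0$ to $\pi$ along a subarc. Consider an infinitesimal rotation of $\Hn$ about $o$ that moves the axis. Its normal component is a Jacobi field with mean zero on each orbit. It vanishes on the orbits of the two ends of the subarc, but not identically between them. On a slightly longer subarc we then find a field with $\delta V=0$ and $Q<0$. This contradicts \eqref{eq:Q} and proves the claim.

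Let $\bar y=\sinh\bar\rho$ be the maximum of $y$ on $e$. By Proposition~\ref{prop:far}, $\bar y\le100$. Almost every vertical segment going down from $e$ leaves $B$ at a point with $\cos\varphi<0$ and $y\le\bar y$. By \eqref{eq:turn}, at such points $|\mathrm dt|\le\bar y\dd\varphi/(n-2)$. They lie on at most eight arcs, on each of which $\varphi$ increases by at most $\pi$. Hence
\[
K_e\le a_e\le(1+100^2)\,\frac{8\pi\bar y}{n-2}<\frac{\bar y}4 .
\]
If $\bar y$ is attained at an endpoint, we are done. Otherwise $\tau=\kappa+|F_e|y^{-m}\ge\coth\bar\rho$ on all of $e$, and so
\[
\frac{\bar y}4>a_e\ge\coth\bar\rho\,\bigl(\cosh\bar\rho-\cosh\rho(x_1)\bigr)\ge\frac{\bar y^2-y(x_1)^2}{2\bar y}.
\]
Then $y(x_1)>\bar y/\sqrt2$, and again $K_e<\bar y/4<Y_e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rev}]
We multiply the inequality of Lemma~\ref{lem:face} by the positive part $F^+(A)$ and sum over the faces. Orient each edge from $A$ to $B$ so that $F(A)\ge F(B)$. Then
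\[
0\ge\sum_eF_e\Bigl[\bigl(F^+(A)+F^+(B)\bigr)K_e+\bigl(F^+(A)-F^+(B)\bigr)Y_e\Bigr].
\]
Each term is at least $\bigl(F^+(A)^2-F^+(B)^2\bigr)a_e$. This is clear if $F(A)\le0$, and it follows from \eqref{eq:signs} if $F(B)\ge0$. If $F(A)>0>F(B)$, then $K_e+Y_e\ge0$ by Lemma~\ref{lem:edge}, applied with the opposite orientation. So the term is at least $F(A)^2(K_e+Y_e)\ge F(A)^2a_e$.

In the hyperbolic plane $\Delta y=2y$. The divergence theorem therefore gives
\[
0\ge\sum_AF^+(A)^2\sum_{e\subset\partial A}a_e=\sum_{A\text{ positive}}F(A)^2\int_A2y\dd\Ha^2 .
\]
Hence there is no positive face.

If there were a negative face, Lemma~\ref{lem:lowest} would give a face $A$ of label $3$ with $F(A)=0$ and with a negative neighbor. All its edges have $F_e\ge0$ and $\kappa\ge0$, so $K_e\ge0$ by \eqref{eq:signs}. One of them has $F_eY_e>0$. This contradicts Lemma~\ref{lem:face}.
\end{proof}

\section{Umbilical minimizers are standard}\label{sec:end}

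The last step follows the scheme of \cite{MN25a}: we obtain a Voronoi representation, and then show that all chambers are adjacent.

\begin{proposition}\label{prop:umbilical}
An extremal cluster with $h\equiv0$ is a standard triple bubble.
\end{proposition}

\begin{proof}
\step{Step 1: Voronoi representation.}
We have $\II=\kappa\,\mathrm{Id}$ and $\tau=\kappa$. Given $a\in\R^3$, set $a_0=0$ and $a_{ij}=a_i-a_j$. The field $f=ya_{ij}$ satisfies $Lf=d\,y^{-2}f$, because $Lp_N=0$ for $N\in V^\perp$. It is also compatible. Indeed, at a point of $\Sigma^2$ write $a_{ij}=\ip Z{\nu_{ij}}$ for a vector $Z$. Then
\[
\partial_\mu f-\kappa f^*=\ip Z\nu\ip{\nabla y}\mu-\ip{\nabla y}\nu\ip Z\mu ,
\]
which is invariant under rotations of the frame $(\mu,\nu)$.

The adjacency graph is connected, so the map $a\mapsto\delta V(ya_{ij})$ is positive definite. Given $\theta\in V$, we can thus choose $a$ with $\delta V(yw_\theta+ya_{ij})=0$, and Lemma~\ref{lem:gap} gives $w_\theta=-a_{ij}$. Hence there are $c_0=0,c_1,c_2,c_3\in V$ with $w=c_j-c_i$ on $\E(i,j)$. Let $\ell_i(p)\defeq\kappa_i+\ip{c_i}p$. By \eqref{eq:w},
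\begin{equation}\label{eq:walls}
\ell_i=\ell_j\quad\text{and}\quad\nu_{ij}=\nabla(\ell_j-\ell_i)\qquad\text{on }\E(i,j).
\end{equation}
In particular \eqref{eq:gram} holds for all adjacent pairs.

The projection onto $V$ identifies the quotient of $\{y>0\}$ with the convex set $\mathcal K$ of future vectors $z\in V$ with $\ip zz<-1$. The $\ell_i$ are affine on $\mathcal K$. Let $u$ be equal to $\ell_i$ on $\E(i)$. By \eqref{eq:walls}, $u$ has no jumps, and its distributional Hessian is a nonnegative measure. So $u$ is convex and $u=\max_i\ell_i$. By \eqref{eq:walls} again, the interior of the convex set $\{u=\ell_i\}$ contains no interface. Hence the $\ell_i$ are distinct and
\begin{equation}\label{eq:voronoi}
\E(i)=\{\ell_i>\ell_j\text{ for all }j\ne i\}.
\end{equation}

\step{Step 2: non-adjacent chambers do not touch.}
This holds for every minimizer of the form \eqref{eq:voronoi}, with arbitrary $c_i\in\R^{n,1}$. Suppose that $x$ lies in the closures of two non-adjacent chambers. The functions $\ell_j$ that are maximal at $x$ have distinct gradients there. Otherwise the difference of two of them would have constant sign, and a chamber would be empty. So the blow-up at $x$ is the normal fan of the convex hull of these gradients. By Theorem~\ref{thm:structure}(iii), this polytope has two vertices that are not joined by an edge. Having at most four vertices, it is a planar quadrilateral. Then four half-hyperplanes meet along a common boundary, which is not minimizing.

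\step{Step 3: all chambers are adjacent.}
Suppose that $\E(i)$ and $\E(j)$ are not adjacent, with $i\ne0$, and let $a,b$ be the other two labels. Set $U_l\defeq\{\ell_l>\max(\ell_a,\ell_b)\}$ for $l=i,j$. These sets are convex in $\mathcal K$, and we claim that they are disjoint. On $U_i\cap U_j$ the function $\ell_i-\ell_j$ does not vanish, say it is positive. Since $\E(j)\ne\emptyset$, we have $U_j\not\subset U_i$. So if the two sets met, there would be a point of $U_j\cap\partial U_i$. There $\ell_j>\ell_i$, against continuity.

Thus $\E(i)=U_i$ and $\E(j)=U_j$. By Step~2 and the connectedness of $\Sigma$, each of them is adjacent to both $\E(a)$ and $\E(b)$. So both meet the umbilical hypersurface $S\defeq\{\ell_a=\ell_b\}$.

The identity component of the group of isometries preserving $\ell_a-\ell_b$ acts transitively on $S$. We slide $U_i$ along a path $g_t$ in this group until it first touches $\overline{U_j}$. This amounts to replacing $\ell_i$ by $\ell_a+(\ell_i-\ell_a)\circ g_t^{-1}$. Before contact, the volumes and the perimeter do not change. So the limit cluster is minimizing. The contact set has zero area, since otherwise the perimeter would drop. This contradicts Step~2.

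Hence \eqref{eq:gram} holds for all six pairs. For $i\ge1$ the set $\{\ell_i>0\}$ is nonempty and bounded, so $c_i$ is future timelike and $\kappa_i>1$. Thus $\E$ is standard.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n$ larger than a numerical constant, Propositions~\ref{prop:dichotomy} and~\ref{prop:rev} show that every extremal cluster has $h\equiv0$. It is standard by Proposition~\ref{prop:umbilical}, and Proposition~\ref{prop:reduction} concludes the proof.
\end{proof}

\appendix

\section{The family of standard triple bubbles}\label{app:standard}

The computations below are the hyperbolic counterpart of those in \cite{MN25a,MN23}.

\begin{proof}[Proof of Proposition~\ref{prop:standard}]
Let $G$ be the $3\times3$ matrix with $G_{ii}=1$ and $G_{ij}=\frac12$ for $i\ne j$. Then \eqref{eq:gram} reads $\ip{c_i}{c_j}=G_{ij}-\kappa_i\kappa_j$. For $\kappa\in(1,\infty)^3$ we have $q\defeq\kappa\cdot G^{-1}\kappa\ge\kappa_1^2>1$. So this Gram matrix has signature $(2,1)$, and all its entries are negative. Hence the $c_i$ exist, are linearly independent, and are unique up to isometries.

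Let $z$ be the vector in their span with $\ip{c_i}z=-\kappa_i$. It is future directed and $\ip zz=q/(1-q)<-1$. So $z$ is the projection of a point of $\Hn$ at which all $\ell_i$ vanish, and all six interfaces are nonempty. Moreover $\phi\defeq-p_z-1$ is positive.

A variation $\delta\kappa=a$ is realized by $\delta c_i=a_iz$, so that $\delta\ell_i=-a_i\phi$. On $\E(i,j)$ we have $\nu=\nabla(\ell_j-\ell_i)$. Therefore $\delta v=-Ma$, where $M$ is the symmetric matrix with
\[
a\cdot Ma=\sum_{i<j}(a_i-a_j)^2\int_{\E(i,j)}\phi,\qquad a_0=0 .
\]
It is positive definite with negative off-diagonal entries, so $M^{-1}$ has nonnegative entries. Since $\partial_\nu\phi=\kappa_{ij}\phi$ and $\Delta\phi=n(\phi+1)$,
\begin{equation}\label{eq:M}
(M\kappa)_i=n\int_{\E(i)}(\phi+1)\ge nv_i .
\end{equation}
Integrating $\Delta\ell_i=n(\ell_i-\kappa_i)$ over $\E(i)$ gives $\per=n\bigl(\kappa\cdot v-\int_{\Hn}\max_i\ell_i\bigr)$. By \eqref{eq:M} it follows that $\delta\per=n\kappa\cdot\delta v+a\cdot M\kappa=m\kappa\cdot\delta v$. Hence $\mathcal J(\kappa)\defeq\per-m\kappa\cdot v$ has gradient $-mv$ and Hessian $mM$. In particular $\kappa\mapsto v$ is an injective local diffeomorphism.

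The chamber $\E(i)$ lies in the ball $\{\ell_i>0\}$, whose radius $R_i$ satisfies $\coth R_i=\kappa_i$. This gives (ii), and shows that $v_i\to0$ as $\kappa_i\to\infty$. The distance $r_{ij}$ between the centers of two of these balls satisfies
\[
\cosh r_{ij}=(\kappa_i\kappa_j-\tfrac12)\sinh R_i\sinh R_j\ge\tfrac12\sinh R_i\cosh R_j .
\]
As $\kappa_i\to1$, the other two balls are thus seen from the center of the $i$-th under vanishing angles, and $v_i\to\infty$. So $\kappa\mapsto v$ is proper, and it is a diffeomorphism onto $(0,\infty)^3$. By convexity of $\mathcal J$,
\begin{equation}\label{eq:legendre}
I_*(v)=\inf_{\kappa\in(1,\infty)^3}\bigl(\mathcal J(\kappa)+m\kappa\cdot v\bigr),
\end{equation}
and (i) follows.

The first inequality in (iii) is a consequence of (i). By \eqref{eq:M}, $M^{-1}v\le\kappa/n$ entrywise, so $|\delta\log\kappa_i|\le\frac1n\max_j|\delta\log v_j|$. Comparing $v$ with the vector in which $v_i$ and $v_j$ are exchanged gives the second inequality.

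For (iv), we extend $I_*$ by formula \eqref{eq:legendre}. Only the inequality on the boundary needs a proof. Keep the pressures of the standard double bubble, or of the ball, with the nonzero volumes, and let the other pressures tend to infinity. Then $\mathcal J(\kappa)+m\kappa\cdot v$ converges to the perimeter of that double bubble or ball, or to $0$ if $v=0$. This limit equals $I(v)$, by \cite[Theorem~1.3]{Wan26a} and the isoperimetric inequality.
\end{proof}

\section{A slicing lemma}\label{app:slicing}

We compare a set, slice by slice, with spherical caps, in the spirit of \cite{Law14}. The point is that the angle of the caps can be kept small at a cost independent of the volume. We write $\nu^\perp$ for the part of $\nu$ orthogonal to $e_\xi$.

\begin{lemma}\label{lem:slicing}
Let $E\subset\Hn$ be a bounded set of finite perimeter. Let $\xi$ be a future null vector such that $\nu\ne\pm e_\xi$ almost everywhere on $\partial^*E$, and let $\alpha\in(0,\pi]$. Then there is a Borel function $\beta$ of $s_\xi$, with values in $[0,\alpha]$, such that
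\[
\int_{\partial^*E}\bigl(\cos\beta\,\ip\nu{e_\xi}+\sin\beta\,|\nu^\perp|\bigr)\dd\Ha^m\ge I_1(|E|)-2\omega_m\cot^m\frac\alpha2 .
\]
\end{lemma}

\begin{proof}
\step{Step 1: slicing.}
Use the upper half-space model with $t\defeq\log s_\xi=-\log x_n$. The level sets of $t$ are isometric to $\R^m$. Let $a(t)=\omega_mr(t)^m$ be the area of the slice of $E$. Since $\dive e_\xi=m$, the image under $t$ of the measure $\ip\nu{e_\xi}\Ha^m$ on $\partial^*E$ is $ma-a'$. By the assumption and the coarea formula, $a$ is absolutely continuous. By the Euclidean isoperimetric inequality, the slices have perimeter at least $ma/r$. We set $\beta=0$ where $a=0$. It is then enough to bound from below
\begin{equation}\label{eq:sliced}
\int_{\{a>0\}}\Bigl(-a'\cos\beta+m\Bigl(\cos\beta+\frac{\sin\beta}r\Bigr)a\Bigr)\dd t .
\end{equation}

\step{Step 2: caps.}
Consider the solid Euclidean spherical cap that lies below a disk of radius $r$ in $\{x_n=1\}$, and whose normal on the rim makes the angle $\beta\in(0,\pi)$ with $e_\xi$. It is compact in $\Hn$ exactly when $r<\cot\frac\beta2$. Its curved boundary has hyperbolic curvature $\kappa=\cos\beta+r^{-1}\sin\beta$. Its volume $u$ increases from $0$ to $\infty$, with positive derivative, in each of $r$ and $\beta$. So the area $S$ of the curved boundary is a smooth function of $a=\omega_mr^m$ and $u$ on $(0,\infty)^2$, and the first variation formula gives
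\[
\mathrm dS=\cos\beta\dd a+m\kappa\dd u .
\]

Let $a_\alpha(u)<\omega_m\cot^m\frac\alpha2$ be the base area of the cap with angle $\alpha<\pi$ and volume $u$, and let $a_\pi=0$. Define a $C^1$ function by
\[
S_\alpha(a,u)\defeq\begin{cases}S(a,u)&\text{if }a\ge a_\alpha(u),\\ S(a_\alpha(u),u)+(a-a_\alpha(u))\cos\alpha&\text{if }a<a_\alpha(u).\end{cases}
\]
Let $\beta(a,u)\in(0,\alpha]$ be the angle of the cap used in this formula. In the second case that cap has base radius larger than $r$. So in both cases
\begin{equation}\label{eq:calib}
\partial_aS_\alpha=\cos\beta,\qquad\partial_uS_\alpha\le m\Bigl(\cos\beta+\frac{\sin\beta}r\Bigr).
\end{equation}

Put $T\defeq S_\alpha(0,\cdot)$ if $\alpha<\pi$, and $T\defeq I_1$ if $\alpha=\pi$. The derivative $T'=m\kappa$ is decreasing and $T(0)=0$, so $T$ is subadditive. The isoperimetric inequality for caps reads $S+a\ge I_1(u)$. It shows that $T\ge I_1-2a_\alpha$, and that $\liminf S_\alpha(a,u')\ge T(u)$ as $(a,u')\to(0,u)$. Also, $S_\alpha\to0$ as $(a,u)\to(0,0)$.

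\step{Step 3: conclusion.}
On each component $(t_1,t_2)$ of $\{a>0\}$ set $u(t)\defeq\int_t^{t_2}a$ and $\beta\defeq\beta(a(t),u(t))$. By \eqref{eq:calib}, the integrand in \eqref{eq:sliced} is at least $-\frac{\mathrm d}{\mathrm dt}S_\alpha(a(t),u(t))$. So its integral over $(t_1,t_2)$ is at least $T(u(t_1))$. Summing over the components, we obtain at least $T(|E|)\ge I_1(|E|)-2\omega_m\cot^m\frac\alpha2$.
\end{proof}

\end{document}
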